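\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Cor}{\mathbf{Cor}}
\newcommand{\DM}{\mathcal{DM}^{\mathrm{eff}}}
\newcommand{\Rt}{R\Gamma_{\mathrm{t}}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\kb}{{\bar k}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Res}{Res}
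\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{The optimal topology for integral $p$-adic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the \'etale covers along which an integral $p$-adic cohomology can satisfy descent. Without resolution of singularities, we show that tame de Rham--Witt cohomology is a motivic integral model of rigid cohomology which computes log crystalline cohomology, and that it has universal descent along an \'etale cover if and only if the cover is tame. No theory with Nisnevich descent and finitely generated cohomology groups can do better. Along the way we prove that, over an infinite field, finite generation alone forces $\A^1$-invariance.
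\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a perfect field $k$ of characteristic $p>0$, put $W=W(k)$, and write $\Sm(k)$ for the category of smooth separated $k$-schemes of finite type. In this paper an \emph{integral $p$-adic cohomology} is a functor of $\infty$-categories
\[
T\colon \Sm(k)^{\rm op}\to \cD^{\geq 0}(W)
\]
with Nisnevich descent, such that $T(\Spec k')\simeq W(k')$ naturally in the finite extension $k'/k$. One would like the following:
\begin{enumerate}[label=(\roman*)]
\item\label{i} $T(X)[1/p]$ is the rigid cohomology of $X$;
\item\label{ii} $T(X)$ is a perfect complex;
\item\label{iii} $T$ has descent along as many \'etale covers as possible.
\end{enumerate}
Here $T$ has \emph{descent} along $U\to X$ if $T(X)$ is the limit of $T$ on the \v Cech nerve. It has \emph{universal descent} if this stays true after every base change in $\Sm(k)$. An \'etale cover $U\to X$ is \emph{tame} \cite{HS} if every valuation of a residue field of $X$, trivial on $k$, has a tamely ramified extension to the residue field of some point of $U$ above it.

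Abe and Crew \cite{AC} proved that \ref{i} and \ref{ii} are incompatible with descent along all finite \'etale covers. Their obstruction is the Euler characteristic of a wildly ramified $p$-cover of curves. In the positive direction, Ertl--Shiho--Sprang \cite{ESS} obtained \ref{i} and \ref{ii} from strong forms of resolution of singularities. Merici \cite{Mer} constructed unconditionally a theory $R\Gamma_p$ on Voevodsky's category $\DM(k,\Z)$, with maps to crystalline and rigid cohomology. Assuming resolution, he showed that it computes log crystalline cohomology, satisfies \ref{i} and \ref{ii}, and has tame descent \cite{Mer,Mer2}. Annala--Hoyois--Iwasa \cite[Proposition 6.27]{AHI} constructed, without resolution, a motivic spectrum which satisfies \ref{i} and computes the log crystalline cohomology of projective normal crossing compactifications; they do not establish tame descent. The tame de Rham--Witt cohomology of Merici--R\"ulling--Saito \cite{MRS} has tame descent by definition, but its comparison with log crystalline cohomology is proved there under strong resolution.

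Our first result gives a single theory with all these comparisons, with no hypothesis on $k$, and identifies its descent exactly.

\begin{thm}\label{thm:main}
Tame de Rham--Witt cohomology is an integral $p$-adic cohomology $\Rt$ which factors through $\DM(k,\Z)$. It has the following properties.
\begin{enumerate}
\item There is a natural map $\Rt(X)\to R\Gamma_{\rm crys}(X/W)$. If $X=\ol X-D$ with $\ol X$ smooth and $D$ a strict normal crossing divisor, it factors through a map
\[
\Rt(X)\to R\Gamma_{\rm crys}((\ol X,D)/W),
\]
and the latter is an equivalence if $\ol X$ is proper.
\item For all $X$ there is a natural isomorphism $\Rt(X)[1/p]\cong R\Gamma_{\rm rig}(X)$ in the derived category. The complex $\Rt(X)$ is bounded, and each cohomology group is the sum of a finite free $W$-module and a module killed by a power of $p$.
\item $\Rt$ has universal descent along an \'etale cover if and only if the cover is tame.
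\item $\Rt$ has descent along a finite \'etale Galois cover if and only if the cover is tame.
\end{enumerate}
\end{thm}

The second result says that no other construction can improve on (3) and (4).

\begin{thm}\label{thm:optimal}
Let $T$ be an integral $p$-adic cohomology which has finitely generated cohomology groups, or which is $\A^1$-invariant.
\begin{enumerate}
\item Every \'etale cover along which $T$ has universal descent is tame.
\item Let $Y\to X$ be a finite \'etale Galois cover with group $G$ which is not tame. Then $T(Y)^{hG}$ has cohomology in arbitrarily large degrees. In particular, descent along $Y\to X$ fails if $T(X)$ is bounded.
\end{enumerate}
\end{thm}

Thus, among the topologies generated by \'etale covers, the tame topology is the finest one for which such a theory can be a sheaf. Condition \ref{i} is not used. Part (2) concerns a single cover in any dimension, with no base change. It applies for instance to the product of a wild cover with an elliptic curve, where all Euler characteristics vanish. The two hypotheses of Theorem \ref{thm:optimal} are linked by the following fact; Proposition \ref{prop:auto} is a version for finite fields.

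\begin{thm}\label{thm:auto}
If $k$ is infinite, every functor from $\Sm(k)^{\rm op}$ to finite-dimensional vector spaces over a field of characteristic $p$ is $\A^1$-invariant.
\end{thm}

We do \emph{not} prove that the torsion in Theorem \ref{thm:main}(2) is finitely generated for all $X$. By (1), condition \ref{ii} holds whenever $X$ has a normal crossing compactification, for example in dimension at most $3$ \cite{CP}. Nor do we compare $\Rt$ with $R\Gamma_p$ in the absence of resolution. An anonymous Lean proof of resolution in positive characteristic has been announced (see \cite[Remark 2]{JS}); we do not use it. Granting resolution, $\Rt$ satisfies \ref{ii} for all $X$ and has the same values as $R\Gamma_p$. To our knowledge, Theorems \ref{thm:optimal} and \ref{thm:auto} and the ``only if'' parts of Theorem \ref{thm:main} are new even then.

Here is the plan of the proofs. Theorem \ref{thm:main}(1) and (2) reduce to the acyclicity of the unit disc over an arbitrary valuation ring (Theorem \ref{thm:disc}). We prove it by a Cauchy formula, once we know that traces preserve tame Witt forms, also for extensions with defect. The model is the Mittag-Leffler argument of Bartenwerfer and van der Put in rigid geometry, which is used in \cite{MRS2}. For Theorem \ref{thm:optimal} we pass to a curve with a totally wild point at infinity. Wild inertia acts trivially on the tangent line there, so it fixes a tangential base point in the sense of Deligne. As a result the cohomology of a classifying space splits off the descent complex, and this cohomology is unbounded. Theorem \ref{thm:auto} uses nilpotent groups of triangular automorphisms of large class, an idea familiar from the work of Cornulier and Mathieu on the non-linearity of automorphism groups of affine spaces.

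\section{Recollections}

\subsection{Recollections on the tame site}

A \emph{valued field} is a field $K$ with a valuation ring $K^+\supseteq k$. Its \emph{tame closure} $K^{\rm t}$ is the maximal tamely ramified extension of its strict henselization. It contains an algebraic closure $\kb$ of $k$, and its absolute Galois group is pro-$p$. We call $K$ \emph{tamely closed} if $K=K^{\rm t}$; this property passes to finite extensions. An \'etale map $U\to X$ is a tame cover exactly when all the maps $\Spec k(x)^{\rm t}\to X$ lift to $U$.

A \emph{pair} $\cU=(U,\wt U)$ is a quasi-compact open immersion of quasi-compact separated $k$-schemes with $U$ essentially smooth, that is, a limit of objects of $\Sm(k)$ along affine \'etale maps. The quasi-compact space $\Spa(\cU)$ consists of the $(x,k(x)^+)$ with $x\in U$ and $k(x)^+$ a valuation ring with a centre on $\wt U$. A family of maps of pairs, \'etale on the open parts, is a tame cover if every point of $\Spa$ has a tamely ramified lift. An \emph{admissible blow-up} of $\wt U$ is the blow-up of an ideal of finite type which is trivial on $U$.

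\emph{Affine pairs} are written $(B,\wt B)$, and are always of the form $B=\wt B[1/\pi]$ for a non-zero-divisor $\pi$. A \emph{local pair} $(A,A^+)$ consists of a local ring $(A,\fm,K)$ and the preimage $A^+$ of a valuation ring $K^+$. It is affine, because $K^+$ has finite rank. It is \emph{tamely henselian} if $A$ is henselian and $K$ is tamely closed. We use the following facts.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} The tamely henselian local pairs at the points of $\Spa(\cU)$ form a conservative family of points of the tame topos. Tame cohomology commutes with filtered colimits of sheaves and with cofiltered limits of affine pairs. Hence stalks of higher direct images are computed by base change to these local pairs \cite{Hub,MRS}.
\item\label{T2} For a tame sheaf $\cF$ of $\Z_{(p)}$-modules,
\[
H^i(\cU,\cF)=\colim_Y H^i(Y_{\text{\'et}},\cF_Y),
\]
where $Y$ runs over the admissible blow-ups of $\wt U$ and $\cF_Y(Y')=\cF(U\times_YY',Y')$ \cite[Theorem 7.2]{MRS}.
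\item\label{T3} For an affine pair, the local rings of $\varprojlim Y$ are the rings $A^+$ of local pairs, with $A=A^+[1/\pi]$ \cite[Proposition 2.2.1]{Tem}.
\end{enumerate}

\subsection{Recollections on de Rham--Witt forms}

We write $\dlog u=[u]^{-1}d[u]$. One has $\dlog u\dlog u=\dlog u\dlog(1-u)=0$. For essentially smooth rings and schemes we have the following.

\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} If $B\to B'$ is \'etale, so is $W_n(B)\to W_n(B')$, and $W_n\Omega_{B'}=W_n(B')\otimes_{W_n(B)}W_n\Omega_B$. This holds for all $k$-algebras \cite{Ill}.
\item\label{W2} Each element of $W_n\Omega_{B[t^{\pm1}]}$ is uniquely a finite sum
\[
\sum_{i\in\Z}\bigl(a_i[t]^i+b_i[t]^i\dlog t\bigr)+\sum_{s=1}^{n-1}\sum_{p\nmid i}\bigl(V^s(a_{s,i}[t]^i)+dV^s(b_{s,i}[t]^i)\bigr)
\]
with \emph{coefficients} $a_i,b_i\in W_n\Omega_B$ and $a_{s,i},b_{s,i}\in W_{n-s}\Omega_B$. It is regular at $t=0$ if and only if $b_0=0$ and no negative $i$ occurs. The algebra is graded by the weights $i$ and $i/p^s$ (\cite[Theorem B]{HM}, \cite{LZ}).
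\item\label{W3} The $W_n\Omega^q$ are presheaves with transfers, compatibly with $F$, $V$, $d$ and restriction. The resulting traces satisfy the projection formula and $\Tr\dlog u=\dlog \mathrm{Nm}(u)$ (\cite[Appendix B]{KSY}, \cite[\S7]{RS}).
\item\label{W4} For a strict normal crossing divisor $D\subset\ol X$, the complex $W_n\Omega^\bullet_{\ol X}(\log D)$ is the algebra generated by regular forms and by $\dlog$ of functions invertible off $D$. It computes log crystalline cohomology. If $D=\{u=0\}$ is smooth, the residue $\alpha+\beta\dlog u\mapsto\beta|_D$ is well defined (\cite{HK,Mok}).
\end{enumerate}

In the last situation we also have
\begin{equation}\label{eq:vanish}
\beta|_D=0\quad\Longrightarrow\quad \beta\dlog u\ \text{ is regular and restricts to zero on }D.
\end{equation}
Indeed, $\beta$ lies in the differential ideal generated by the $V^s[ua]$, and $V^s[ua]\dlog u=V^s([a]d[u])$.

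By \ref{W2}, multiplication by $c_1(\cO(1))$ identifies $W_n\Omega^{q-1}_B$ with $H^1(\P^1_B,W_n\Omega^q)$. For a field $L$ and a closed point $x\in\P^1_L$, define $\Res_x$ as the composite
\[
W_n\Omega^q_{L(t)}\to H^1_x(\P^1_L,W_n\Omega^q)\to H^1(\P^1_L,W_n\Omega^q)\cong W_n\Omega^{q-1}_L,
\]
with the sign for which $\Res_0$ is the coefficient $b_0$. The sum of all residues of a form is zero. If $x$ is rational with uniformizer $u$ and $\beta$ is regular at $x$, then $\Res_x(\beta\dlog u)=\beta(x)$ by \eqref{eq:vanish}. For a non-constant $g\colon\P^1_L\to\P^1_L$, the trace is the identity on $H^1(\P^1_L,W_n\Omega^q)$ by \ref{W3}, since the norm of $\cO(1)$ is $\cO(1)$. Hence
\begin{equation}\label{eq:restr}
\Res_{g=0}\eta:=\sum_{g(x)=0}\Res_x\eta=\Res_0(\Tr_g\eta).
\end{equation}

\section{Complements on tame forms}

The sheaves of this section are those of \cite{MRS}. We define them in the form we need and prove the properties we use.

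\begin{defn}
For a valued field $K$, let $W_n\Omega^+_K\subseteq W_n\Omega_K$ be the differential graded subalgebra generated by $W_n(K^+)$ and $\dlog K^\times$. For a local pair $(A,A^+)$, let $W_n\Omega_A^+\subseteq W_n\Omega_A$ be the preimage of $W_n\Omega^+_K$. Elements of these algebras are called \emph{tame}.
\end{defn}

Tame forms are stable under $V$, since $V(\alpha\dlog u)=V(\alpha)\dlog u$.

\begin{lemma}\label{lem:basic}
Let $K$ be a valued field.
\begin{enumerate}[label=(\alph*)]
\item Let $M\subseteq K^\times$ be a subgroup such that $K^\times=M\cdot(K^+)^\times$ and $M\cap K^+$ generates $K^+$ additively. Then $W_n\Omega_K^+$ is spanned by the $V^s[y]\lambda$ and $dV^s[y]\lambda$, where $y\in M\cap K^+$ and $\lambda$ is a product of elements of $\dlog M$.
\item If $K^+\to L^+$ is an ind-\'etale map of valuation rings, then $W_n\Omega_L^+=W_n(L^+)\otimes_{W_n(K^+)} W_n\Omega_K^+$. If $L\subseteq K^{\rm t}$ is a valued extension of $K$, then $W_n\Omega_K\cap W_n\Omega_L^+=W_n\Omega_K^+$.
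\item An element of $W_n\Omega_{K[t^{\pm1}]}$ is tame for the Gauss valuation of $K(t)$ if and only if its coefficients are tame.
\item For a local pair, $W_n\Omega_A^+$ is generated as a differential graded algebra by $W_n(A^+)$ and $\dlog A^\times$.
\end{enumerate}
\begin{proof}
(a) The span is stable under $d$, and it contains $W_n(K^+)$ by induction along the $V$-filtration. For $s\geq s'$ and $z=yy'^{p^{s-s'}}$ we have
\[
V^s[y]\,V^{s'}[y']=p^{s'}V^s[z],\qquad V^s[y]\,dV^{s'}[y']=V^s[z]\dlog y'.
\]
With the Leibniz rule, this shows that the span is an algebra. So it also contains $\dlog (K^+)^\times$.

(b) The first claim follows from \ref{W1} and $L^\times=K^\times(L^+)^\times$. By faithful flatness, it reduces the second claim to the case where $K$ is strictly henselian and $L=K(b)$, with $b^\ell\in K$ for a prime $\ell\neq p$ and $|b|\notin|K|$. Apply (a) to $L$ with $M=K^\times b^{\Z}$. All the $\lambda$ lie in $W_n\Omega_K^+$. Averaging over the Galois group fixes a spanning element if $y\in K$ and kills it otherwise. So invariant tame forms lie in $W_n\Omega^+_K$.

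(c) Let $N$ be the group of forms with tame coefficients. Let $N'$ be the span defined as in (a) for $M=K^\times t^{\Z}$. As in (a), $N'$ is a differential graded algebra containing $W_n(K^+[t^{\pm1}])$. These algebras are stable under $V$ as $n$ varies, so $N\subseteq N'$.

Conversely, $N$ contains $V^s[ct^i]=V^{s-e}(V^e[c]\cdot[t]^{i/p^e})$ for $c\in K^+$, where $e=\min(s,v_p(i))$. It is stable under $d$ and under multiplication by $\dlog K^\times$. It is stable under multiplication by $\dlog t$ because
\[
\pm i\,V^s(a[t]^i)\dlog t=p^sdV^s(a[t]^i)-V^s(da\cdot[t]^i).
\]
Thus $N=N'$. It follows that $W_n\Omega^+_{K(t)}$ is obtained from $N$ by inverting the $[f]$, for $f=\sum c_it^i\in K^+[t]$ with a unit coefficient.

It remains to see that $[f]$ is injective on $W_n\Omega_{K[t^{\pm1}]}/N$. By the weight grading, this quotient has the form $N_0[\tau^{\pm1}]$, where $\tau=[t]$ and $N_0$ is a $W_n(K^+)$-module. We have $[f]^{p^n}=(\sum[c_i]\tau^i)^{p^n}$. A polynomial with a unit coefficient acts injectively on $N_0[\tau^{\pm1}]$ by McCoy's theorem.

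(d) The subalgebra in question surjects onto $W_n\Omega_K^+$. The kernel of $W_n\Omega_A\to W_n\Omega_K$ is $I+dI$, with $I=W_n(\fm)W_n\Omega_A$. Now $W_n\Omega_A$ is the localization of $W_n\Omega_{A^+}$ at $[\pi]$, and $W_n(\fm)\subseteq W_n(A^+)$ is $[\pi]$-divisible. So $I$ lies in the image of $W_n\Omega_{A^+}$.
\end{proof}
\end{lemma}

The next proof follows the method of Bass and Tate for norms in Milnor $K$-theory. It is insensitive to the defect of the extension.

\begin{prop}\label{prop:trace}
Let $L$ be a finite extension of a valued field $K$. If $\omega\in W_n\Omega_L$ is tame for every extension of the valuation, then $\Tr_{L/K}\omega$ is tame.
\begin{proof}
By base change and Lemma \ref{lem:basic}(b) we may assume that $K$ is tamely closed. Then $L/K$ is a tower of extensions of degree $p$, so we may assume $[L:K]=p$. The trace commutes with $V$ and $d$. So by Lemma \ref{lem:basic}(a) we may take $\omega=[y]\lambda$, with $y\in L^+$ and $\lambda$ a product of elements of $\dlog L^\times$. Choose a generator $x\in L^+$ of $L$, with $x=y$ if $y\notin K$.

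Polynomials of degree less than $p$ split over $K$. Hence $L^\times$ is generated by $K^\times$ and the $x-c$ with $c\in K$. For $c\neq c'$ we have
\[
\frac{x-c}{c'-c}+\frac{x-c'}{c-c'}=1,
\]
so $\lambda$ is a sum of products with at most one factor not coming from $K$. By \ref{W3} we are done if $y\in K$. Otherwise we are left with the forms $[x]$ and $[x]\dlog(x-c)$.

Let $R=K^+[x]$, which is finite free over $K^+$. We claim that a form coming from $W_n\Omega_R$ has tame trace. Such a form comes from $Q[X]/(f)$, where $Q$ is a polynomial ring over $k$ mapping to $K^+$, and $f$ is a monic lift of the minimal polynomial of $x$ whose other coefficients are distinct variables of $Q$. The ring $Q[X]/(f)$ is smooth over $k$ and finite flat over $Q$. By base change, the trace comes from $W_n\Omega_Q$, which proves the claim.

This settles $[x]$. If $|c|>1$, then $x-c=-c(1-x/c)$ with $1-x/c\in R^\times$, and the claim applies again. If $|c|\leq1$, then $([x]-[c])\dlog(x-c)$ comes from $W_n\Omega_R$, by \eqref{eq:vanish} for the diagonal of $\A^2$. The remaining term $[c]\dlog(x-c)$ has the tame trace $[c]\dlog\mathrm{Nm}(x-c)$.
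\end{proof}
\end{prop}

\begin{lemma}\label{lem:residue}
Let $L$ be a valued field, $g\in L(t)$ non-constant, and $c\in\P^1(L)$ with $|c|\geq1$. Let $\eta\in W_n\Omega_{L(t)}$ be regular outside $g^{-1}\{0,c,\infty\}$, and tame for every extension of the Gauss valuation of $L(g)$. Then $\Res_{g=0}\eta$ is tame.
\begin{proof}
By \eqref{eq:restr} and Proposition \ref{prop:trace} we may assume $g=t$. Put $h=(1-t/c)^{p^m}=1-(t/c)^{p^m}\in L^+[t]$. For large $m$, the form $[h]\eta$ lies in $W_n\Omega_{L[t^{\pm1}]}$ and $([h]-1)\eta$ is regular at $0$. So $\Res_0\eta$ is the coefficient $b_0$ of $[h]\eta$, which is tame by Lemma \ref{lem:basic}(c).
\end{proof}
\end{lemma}

\begin{defn}
For a pair $\cU$, let $W_n\Omega^{q,+}(\cU)$ be the group of $\omega\in W_n\Omega^q(U)$ whose restriction to $k(x)$ is tame for every $(x,k(x)^+)\in\Spa(\cU)$.
\end{defn}

This is a tame sheaf by Lemma \ref{lem:basic}(b). By Lemma \ref{lem:basic}(d), tameness is an open condition on $\Spa(\cU)$. Hence the sheaf is compatible with limits of pairs, and its value on a local pair is $W_n\Omega_A^{q,+}$. From now on $\cF$ denotes any of the sheaves $W_n\Omega^{q,+}$.

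\begin{lemma}\label{lem:qcoh}
Let $(B,\wt B)$ be an affine pair, $\wt B'$ an \'etale $\wt B$-algebra, and $B'=B\otimes_{\wt B}\wt B'$. Then
\[
H^i((B,\wt B),\cF)\otimes_{W_n(\wt B)}W_n(\wt B')\cong H^i((B',\wt B'),\cF).
\]
In particular, if the boundary of a pair is a Cartier divisor, the sheaves $\cF_Y$ in \ref{T2} are quasi-coherent $W_n\cO_Y$-modules.
\begin{proof}
Let $i=0$. The map is injective by \ref{W1}. Suppose first that $\wt B'=\wt B[1/f]$, and let $\omega\in W_n\Omega_B$ be tame on $\Spa(B',\wt B')$. At a point $(x,K^+)$ of $\Spa(B,\wt B)$, either $f(x)=0$ or $\omega$ is tame for $K^+[1/f]$. In both cases some $[f]^m\omega$ is tame at that point. By openness and quasi-compactness, one $m$ works everywhere. So the $\cF_Y$ are quasi-coherent for the Zariski topology.

In general, for an admissible blow-up $Y$ of $\Spec\wt B$, let $\cG_Y$ be the quasi-coherent pullback of $\cF_Y$ to $Y'=Y\otimes_{\wt B}\wt B'$. By flat base change, $\Gamma(Y',\cG_Y)$ is the left-hand side for $i=0$.

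By \ref{T3}, a local ring $A'^+$ of $\varprojlim Y'$ is local and essentially \'etale over the ring $A^+$ of a local pair. Then $A'^+/\fm A'^+$ is a valuation ring with the same value group as $K^+$. By flatness, $(A',A'^+)$ is a local pair for $A'=A'^+[1/\pi]$. Lemma \ref{lem:basic}(d) and \ref{W1} show that the stalk of $\colim\cG_Y$ at this point is $W_n\Omega_{A'}^{q,+}$. By quasi-compactness, every element of $\cF(B',\wt B')$ is therefore a section of some $\cG_Y$. This proves the case $i=0$.

Admissible ideals become invertible in the rings $A'^+$, so the $Y'$ are cofinal among the admissible blow-ups of $\Spec\wt B'$. The case $i>0$ now follows from \ref{T2} and flat base change.
\end{proof}
\end{lemma}

\section{Application to tame de Rham--Witt cohomology}

\subsection{The disc and the punctured disc}

\begin{thm}\label{thm:disc}
Let $f\colon(U\times\A^1,\wt U\times\A^1)\to(U,\wt U)$ be the projection. Then $f_*\cF$ is the sheaf of forms which are regular at $t=0$ and have tame coefficients, and $R^if_*\cF=0$ for $i>0$.
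\begin{proof}
Forms as described are clearly tame wherever $|t|\leq 1$. The converse is Lemma \ref{lem:basic}(c). For the vanishing we may replace $(U,\wt U)$ by a tamely henselian local pair $(A,A^+)$. Let $\varphi\colon Y\to\P^1_{A^+}$ be an admissible blow-up. By \ref{T2} and Lemma \ref{lem:qcoh}, it suffices to show that $R^i\varphi_*\cF_Y=0$ for $i>0$.

\emph{Step 1: reduction to a global statement.} The centre of $\varphi$ is defined by finitely many homogeneous polynomials. Their coefficients generate a principal ideal of $A^+$. After dividing by a generator, one of the polynomials has a unit coefficient. So $\varphi$ is an isomorphism outside a closed subscheme finite over $A^+$, and $R^i\varphi_*\cF_Y$ is generated by global sections for $i>0$. By the Leray spectral sequence, it is enough to prove that $H^i(Y,\cF_Y)=0$ for $i>1$ and that $H^1(\P^1_{A^+},\varphi_*\cF_Y)\to H^1(Y,\cF_Y)$ is onto.

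\emph{Step 2: a cover by two affines.} Since $\cO_Y$ has no $\pi$-torsion and $\fm$ is $\pi$-divisible, $Y\otimes_{A^+}K^+$ is flat over $K^+$. So the closed fibre of $Y$ has dimension one. The section $t=\infty$ lifts to $Y$, and the residue field of $A^+$ is infinite. Embed $Y$ in a projective space over $A^+$. Choose a linear form $s_0$ which vanishes on this section and has finitely many zeros on the closed fibre. Choose a linear form $s_1$ which vanishes at none of these zeros.

The affine opens $Y_i=\{s_i\neq0\}$ cover $Y$, by properness. This gives the vanishing for $i>1$. The function $g=s_1/s_0$ is non-constant on every fibre of $\P^1_A$, and $g(\infty)=\infty$.

\emph{Step 3: the Cauchy formula.} Represent a class in $H^1(Y,\cF_Y)$ by $\omega\in\cF_Y(Y_0\cap Y_1)$. Thus $\omega$ is tame wherever $|g|=1$. Let $\rho\in W_n\Omega_A^{q-1}$ be the image of the class in $H^1(\P^1_A,W_n\Omega^q)$. Its restriction to $K$ is $\pm\Res_{g=0}\omega_K$, so $\rho$ is tame by Lemma \ref{lem:residue}. The class $\rho\, c_1(\cO(1))$ comes from $H^1(\P^1_{A^+},\varphi_*\cF_Y)$. After subtracting it, we may assume $\rho=0$. Then
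\[
\omega=\omega_0-\omega_1,\qquad \omega_i\in W_n\Omega^q(Y_i\cap\P^1_A),
\]
and we can arrange that $\omega_1$ restricts to zero on $t=\infty$. We show that the $\omega_i$ are tame, so that the class vanishes.

Take a point of $\Spa(\P^1_A,Y)$ with valued residue field $L$, and let $z\in\P^1(L)$ be the corresponding rational point. We may assume $z\neq\infty$. On $\P^1_L$ consider
\[
\eta=\omega_L\dlog(t-z).
\]
It is regular outside $g^{-1}\{0,g(z),\infty\}$. It is tame for every extension of the Gauss valuation of $L(g)$, because such a valuation has its centre in $Y_0\cap Y_1$.

If the centre of $L^+$ lies in $Y_1$, then $|g(z)|\geq1$, and the residue theorem gives
\[
\Res_{g=0}\eta=-\Res_{g=0}\bigl(\omega_1\dlog(t-z)\bigr)=\omega_1(z)-\omega_1(\infty)=\omega_1(z).
\]
If the centre lies in $Y_0$, then $|g(z)|\leq1$, and in the same way
\[
\Res_{1/g=0}\eta=-\omega_0(z)+\omega_1(\infty)=-\omega_0(z).
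\]
The left-hand sides are tame by Lemma \ref{lem:residue}, applied to $g$ and $1/g$ respectively.
\end{proof}
\end{thm}

Call an affine pair $(B,\wt B)$ \emph{standard} if all the sheaves $W_n\Omega^{q,+}$ are acyclic on it, and each $W_n\Omega^{\bullet,+}(B,\wt B)$ is generated as a differential graded algebra by $W_n(\wt B)$ and $\dlog B^\times$.

\begin{prop}\label{prop:standard}
Local pairs are standard. Moreover, let $(B,\wt B)$ be standard.
\begin{enumerate}[label=(\alph*)]
\item If $\wt B'$ is a filtered colimit of \'etale algebras over polynomial rings $\wt B[t_1,\dots,t_c]$, and $(B\otimes_{\wt B}\wt B',\wt B')$ is a pair, then this pair is standard.
\item The pair $(B[t^{\pm1}],\wt B[t])$ is standard. Its tame forms are those with tame coefficients in which no negative $i$ occurs.
\end{enumerate}
\begin{proof}
A local pair has no non-trivial admissible blow-up. So the first claim follows from \ref{T2} and Lemmas \ref{lem:basic}(d) and \ref{lem:qcoh}. Part (a) follows from Theorem \ref{thm:disc}, Lemma \ref{lem:qcoh} and \ref{T1}.

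For (b), let $j\colon(B[t^{\pm1}],\wt B[t])\to(B[t],\wt B[t])$ be the evident map of pairs, and let $\iota$ be the zero section. We claim that $R^mj_*\cF=0$ for $m>0$, and that the residue gives an exact sequence
\begin{equation}\label{eq:gysin}
0\to W_n\Omega^{q,+}\to j_*W_n\Omega^{q,+}\to\iota_*W_n\Omega^{q-1,+}\to0.
\end{equation}
We check this at a tamely henselian local pair $(A,A^+)$ with $t\in\fm$. Note that $(A/t,A^+/tA)$ is again tamely henselian, so $\iota_*$ is exact.

As $k$ is perfect, we can identify $A$ with the henselization of $K[t,t_2,\dots,t_c]$ at the origin. The ring $R=K^++tK[t]_{(t)}$ is a valuation ring of $K(t)$. Write $K=K^+[1/\pi]$. Then $A^+=K^+\oplus\fm$ is the henselization of
\[
\colim_m R[t_2/\pi^m,\dots,t_c/\pi^m]=K^+\oplus(t,t_2,\dots,t_c)K[t]_{(t)}[t_2,\dots,t_c]
\]
along the second summand, because the henselization of an ideal depends only on its structure of non-unital ring. Also $A^+\otimes_RK(t)=A[1/t]$. By (a), applied to the local pair $(K(t),R)$, the pair $(A[1/t],A^+)$ is standard.

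This proves the vanishing of $R^mj_*\cF$. It also shows that the stalk of $j_*\cF$ consists of the forms $\alpha+\beta\dlog t$ with $\alpha,\beta\in W_n\Omega_A^+$. Their residues fill up $W_n\Omega^+_{A/t}$. If $\beta|_{t=0}=0$, then $\beta\dlog t\in W_n\Omega_A^+$ by \eqref{eq:vanish}. So \eqref{eq:gysin} is exact. Now (b) follows from its long exact sequence and from (a).
\end{proof}
\end{prop}

\begin{cor}\label{cor:comp}
Let $\ol X\in\Sm(k)$, and let $X$ be the complement of a strict normal crossing divisor $D$. Then
\[
R\Gamma((X,\ol X),W_n\Omega^{\bullet,+})\simeq R\Gamma(\ol X,W_n\Omega^\bullet(\log D)).
\]
For every pair $(U,\wt U)$, we have $R\Gamma((U,\wt U),\cF)\simeq R\Gamma((U\times\A^1,\wt U\times\P^1),\cF)$.
\begin{proof}
Locally $(X,\ol X)$ is \'etale over a product of discs and punctured discs over $(k,k)$, hence standard. The first claim follows by \ref{W4}.

The second claim can be checked over a tamely henselian local pair $(A,A^+)$. Cover $(\A^1_A,\P^1_{A^+})$ by $(A[t],A^+[t])$ and $(A[t^{\pm1}],A^+[t^{-1}])$. These two pairs and their intersection are acyclic. Their sections are the forms with tame coefficients subject, respectively, to the conditions ``$i\geq0$ and $b_0=0$'', ``$i\leq0$'', and no condition. So the \v Cech complex is a resolution of $W_n\Omega^{q,+}_A$.
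\end{proof}
\end{cor}

\subsection{Transfers and the realization}

For $X\in\Sm(k)$ choose any compactification $\wt X$, possibly singular, and put
\[
\Rt(X)=R\varprojlim_n R\Gamma((X,\wt X),W_n\Omega^{\bullet,+}).
\]

\begin{prop}\label{prop:DM}
This is independent of $\wt X$. Both $\Rt$ and each term of the limit are represented by objects of $\DM(k,\Z)$ with $W$-module structure, and have descent along tame covers.
\begin{proof}
For pairs $\cU,\cX$ of finite type, let $\Cor(\cU,\cX)\subseteq\Cor(U,X)$ be generated by the elementary correspondences $Z$ with the following property: every valuation of a residue field of $Z$ with a centre on $\wt U$ has a centre on $\wt X$. These groups are stable under composition, since the composite of $Z$ and $Z'$ is supported on the image of $Z\times_XZ'$. The condition is empty when $\wt X$ is proper. So $X\mapsto(X,\wt X)$ embeds $\Cor(k)$ in this category, independently of the choices.

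The value of $Z^*\omega$ at $x\in U$ is an integral combination of the $\Tr_{k(z)/k(x)}\omega(z)$, for $z\in Z$ above $x$. By Proposition \ref{prop:trace}, $W_\bullet\Omega^{\bullet,+}$ is therefore a tower of complexes of tame sheaves with transfers.

Let $(A,A^+)$ be tamely henselian. An elementary correspondence $Z\subseteq\Spec A\times X$ is henselian local, and its residue field is tamely closed for the unique extension of $K^+$. A finite morphism induces a closed map on spaces of valuations. Hence $Z$ belongs to the stalk of $\Z_{\rm tr}(\cX)$ exactly when this one valuation has a centre on $\wt X$. Now let $\cY\to\cX$ be a tame cover, and let $Z$ be a finite union of such correspondences. By Hensel's lemma, $Z\to X$ lifts to $Y$ in such a way that these valuations have centres on $\wt Y$.

This lifting is the only input needed in the proof of \cite[Proposition 6.12]{MVW}. So the \v Cech complex of $\Z_{\rm tr}(\cY)$ resolves $\Z_{\rm tr}(\cX)$. As in \cite[6.17--6.23]{MVW}, it follows formally that tame sheaves with transfers have enough injectives, and that these compute tame cohomology.

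Take an injective resolution of the tower and restrict it to $\Cor(k)$. We obtain complexes of presheaves with transfers whose sections compute $R\Gamma((X,\wt X),W_n\Omega^{\bullet,+})$. A tame cover $U\to X$ gives a tame cover of compactified pairs, so these complexes have tame descent. In particular they have Nisnevich descent. They are $\A^1$-invariant by Corollary \ref{cor:comp}. All these properties pass to the limit over $n$.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, except for the ``only if'' parts]
Proposition \ref{prop:DM} gives the factorization and the ``if'' parts of (3) and (4). For (1), take $\wt X$ to be a compactification of $\ol X$, restrict along $(X,X)\to(X,\ol X)\to(X,\wt X)$, and apply Corollary \ref{cor:comp}. In particular $\Rt(\Spec k')=W(k')$.

For (2) we use hypercovers as in \cite[\S5]{Mer}. By \cite[\S9 and Corollary 11.7]{Nak}, $X$ has a proper hypercover $X_\bullet=\ol X_\bullet-D_\bullet$, with $\ol X_\bullet$ smooth and proper and $D_\bullet$ a strict normal crossing divisor. Any two have a common refinement, morphisms of schemes lift to suitable such hypercovers, and there is a functorial isomorphism
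\[
R\Gamma_{\rm rig}(X)\cong R\Gamma_{\rm crys}((\ol X_\bullet,D_\bullet)/W)[1/p].
\]
The functor $\Rt[1/p]$ is an object of $\DM(k,\Q)$. So it has descent for proper hypercovers by smooth schemes (see \cite[\S5]{Mer}). By (1), the right-hand side is therefore $\Rt(X)[1/p]$.

We may choose $\wt X$ of dimension $\dim X$ with Cartier boundary. By \ref{T2} and Lemma \ref{lem:qcoh}, $H^i((X,\wt X),W_n\Omega^{q,+})$ then vanishes unless $0\le i,q\leq\dim X$. So $\Rt(X)$ is bounded.

Each cohomology group $H$ of $\Rt(X)$ is derived $p$-complete, and $H[1/p]$ is finite-dimensional. Choose a finite free submodule $H_0$ which spans $H[1/p]$. Then $H/H_0$ is derived complete and torsion, so it is killed by a power of $p$ \cite{Bha}. Hence the torsion of $H$ has bounded exponent, and the quotient by it is finite free.
\end{proof}

\section{The optimality of the tame topology}

Theorems \ref{thm:optimal} and \ref{thm:auto} are proved here independently of the two preceding sections.

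\subsection{Finite generation and homotopy invariance}

The following statement contains Theorem \ref{thm:auto}.

\begin{prop}\label{prop:auto}
Let $H$ be a functor from $\Sm(k)^{\rm op}$ to finite-dimensional vector spaces over a field of characteristic $p$. For every $X$ there is a finite extension $k'/k$ such that the kernel of the zero section $H(X\times\A^1)\to H(X)$ dies in $H(X_{k'}\times\A^1)$. If $k$ is infinite, one can take $k'=k$.
\begin{proof}
Let $Z=X\times\A^4$, with coordinates $u,s,x,y$, and let $N>\dim H(Z)$. Consider the group of automorphisms of $Z$ of the form
\[
x\mapsto x+a,\quad y\mapsto y+f,\qquad a\in k[s],\ f\in k[u,s,x].
\]
Its exponent divides $p^2$, so it acts on $H(Z)$ by unipotent operators. By Kolchin's theorem, all iterated commutators of length $N+1$ act trivially. Put $\Delta_af=f(x+a)-f(x)$. It follows that $y\mapsto y+\Delta_{a_1}\cdots\Delta_{a_N}f$ acts trivially, for all $f$ and all $a_1,\dots,a_N\in k[s]$.

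Take $f=u\,x\,x^p\cdots x^{p^{N-1}}$. The functions $x^{p^j}$ are additive, so
\[
\Delta_{a_1}\cdots\Delta_{a_N}f=uc,\qquad c=\sum_{\gamma\in\mathfrak S_N}\prod_{j=1}^N a_{\gamma(j)}^{p^{j-1}}.
\]
As a polynomial in the $a_j$, $c$ is non-zero. Choose $a_j\in k[s]$ with $c\neq0$, and choose $s_0$ in a finite extension $k'$ with $c(s_0)\neq0$. If $k$ is infinite we can take $s_0\in k$. Let $\sigma$ be the automorphism $y\mapsto y+uc$. Define $\iota\colon X_{k'}\times\A^1\to Z$ and $r\colon Z\to X\times\A^1$ over $X$ by
\[
\iota(u)=(u/c(s_0),s_0,0,0),\qquad r(u,s,x,y)=y.
\]
Then $r\sigma\iota$ is the projection, while $r\iota$ factors through the zero section. These two maps have the same effect on $H$.
\end{proof}
\end{prop}

\begin{remark}
For finite $k$ the extension cannot be avoided, as the functor $X\mapsto k^{X(k)}$ shows. For infinite $k$, Theorem \ref{thm:auto} and Nakayama's lemma show that every functor $\Sm(k)^{\rm op}\to\cD(W)$ satisfying \ref{ii} is $\A^1$-invariant.
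\end{remark}

\subsection{Reduction to curves}

Let $P$ be a finite $p$-group. A \emph{totally ramified $P$-curve} is a curve $C=\ol C-\{c\}$ with the following properties: $\ol C$ is a smooth connected affine curve over $\kb$ with an action of $P$; the point $c$ is fixed and its ideal is principal; and $P$ acts freely on $C$.

Tameness can be tested on curves; see Kerz--Schmidt \cite{KS} and H\"ubner--Temkin \cite{HT}. We need a curve which sees a whole inertia group, and we give a direct proof by twisting.

\begin{lemma}\label{lem:curve}
Let $Y\to Z$ be a $P$-torsor of $k$-schemes of finite type. Suppose that it is connected over some point $\Spec K\to Z$, where $K$ is a strictly henselian valued field. Then there is a $P$-equivariant $k$-morphism from a totally ramified $P$-curve to $Y$.
\begin{proof}
Replace $Z$ by a smooth affine open subscheme of the closure of the image of $\Spec K$ in $Z_{\kb}$. Then $Y$ is integral. The valuation of $K$ induces a valuation $w$ of $\kb(Y)$ whose inertia group is $P$.

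By de Jong's theorem \cite[Theorem 7.3]{dJ}, there are a smooth projective $\kb$-variety $Y'$ with a faithful action of a finite group $G'$, a surjection $G'\to P$, and an equivariant alteration $Y^\circ\to Y$ from a $G'$-stable dense open $Y^\circ\subseteq Y'$, such that $\kb(Y')^{G'}$ is purely inseparable over $\kb(Z)$. The inertia group of an extension $w'$ of $w$ surjects onto $P$, and so does its $p$-Sylow subgroup $P'$. The group $P'$ fixes the closure of the centre of $w'$ pointwise. So it has a fixed point in $Y'(\kb)$.

Let $F$ be the fraction field of the henselization of $\A^1_{\kb}$ at $0$. The maximal pro-$p$ quotient of its Galois group is free of infinite rank, so there is a Galois extension $F'/F$ with group $P'$. The twist $(Y'\times\Spec F')/P'$ is a smooth geometrically connected $F$-variety, and the fixed point gives it a rational point. As $F$ is henselian, its rational points are Zariski dense. So there is a $P'$-equivariant map $\Spec F'\to Y^\circ\to Y$.

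This gives an $F$-point of $Z$ over which $Y$ is connected, hence totally ramified. Spread it out to a punctured \'etale neighbourhood of $0$, pull back $Y$, and shrink the neighbourhood.
\end{proof}
\end{lemma}

\subsection{Tangential base points}

For a scheme $Y$ with an action of $P$ and a finite $P$-set $S$, put $Y_S=(Y\times S)/P$.

\begin{lemma}\label{lem:tangent}
Let $E\colon\Sm(\kb)^{\rm op}\to\cD(\F_p)$ be an $\A^1$-invariant Nisnevich sheaf. Let $P$ be an abelian $p$-group and $C$ a totally ramified $P$-curve. Then the pullback map
\[
E(\Spec\kb)^{S/P}\to E(C_S)
\]
has a retraction, as a morphism of functors of the finite $P$-set $S$.
\begin{proof}
Let $t$ generate the ideal of $c$. Since $P$ is a $p$-group, $h(t)\equiv t \bmod t^2$ for all $h\in P$. The group $P$ acts on the deformation to the normal cone $D=\Spec\cO(\ol C)[s,t/s]$. For a subgroup $H$ of order $e$, the function $t_H=\prod_{h\in H}h(t)$ generates the ideal of the image of $c$ in $\ol C/H$. Taking invariants degree by degree in $s$ gives
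\[
D/H=\Spec\cO(\ol C/H)[s,u_H]/(u_Hs^e-t_H).
\]

So $D_S$ is smooth, and its fibre at $s=1$ is $\ol C_S$. Its fibre $N_S$ at $s=0$ is a union of affine lines indexed by $S/P$, with coordinates $u_H$. The locus $\Sigma_S=\{u_H=0\}$ is $\A^1\times S/P$. By the congruence above, every map $P/H\to P/H'$ induces the map $u_H\mapsto u_H^{[H':H]}$ on the fibres at $s=0$. Hence the points $u_H=1$ define a section
\[
\epsilon\colon S/P\to N_S-\Sigma_S
\]
which is natural in $S$.

For $Y\in\{\ol C_S,D_S,N_S\}$, let $E_\Sigma(Y)$ be the fibre of $E(Y)\to E(Y-\Sigma_S)$, and let $\theta_Y$ be the composite
\[
E_\Sigma(Y)\to E(Y)\to E(Y\cap\Sigma_S).
\]
These are natural in $S$. The map $(s,u_H)\colon D/H\to\A^2$ is \'etale along $\{u_H=0\}$ and an isomorphism over $\A^1\times\{0\}$. By Nisnevich excision and $\A^1$-invariance, restriction to the two fibres therefore identifies $\theta_{D_S}$ with $\theta_{\ol C_S}$ and with $\theta_{N_S}$.

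Now $\epsilon^*$ is an equivalence on $E(N_S)$, and it factors through $E(N_S-\Sigma_S)$. So $E_\Sigma(N_S)\to E(N_S)$ is null as a natural transformation, and hence so is $\theta_{\ol C_S}$. It follows that the restriction $E(\ol C_S)\to E(\Spec\kb)^{S/P}$ to the points above $c$ extends to $E(C_S)$. This extension is the retraction.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:family}
Let $P$ be elementary abelian of rank $r\geq1$. Let $S$ be the disjoint union of the $P/M$, for $M$ of index $p$, and let $\cE=S^{\bullet+1}$ be its \v Cech nerve. Then $H^m(\cE/P,\F_p)\neq0$ for all large $m$.
\begin{proof}
The fixed locus $\cE^H$ is contractible for $H\neq P$, and empty for $H=P$. Let $\cE^{>H}$ be the union of the $\cE^{H'}$ with $H'\supsetneq H$. The group $P/H$ acts freely on the simplices of $\cE^H$ outside $\cE^{>H}$. So if we filter $\cE/P$ by the order of stabilizers, the graded pieces have as cohomology the Borel cohomology groups
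\[
H^*_{P/H}(\cE^H,\cE^{>H};\F_p),\qquad H\neq P.
\]
The space $\cE^{>H}$ is the homotopy colimit of the contractible spaces $\cE^{H'}$, for $H\subsetneq H'\subsetneq P$. So it is linked by equivariant weak equivalences to the poset of these $H'$, with trivial action. Let $\rho$ be the rank of $P/H$. By the Solomon--Tits theorem, the reduced cohomology of this poset is non-zero and concentrated in degree $\rho-2$; the poset is empty if $\rho=1$.

The piece indexed by $H$ is thus a non-empty finite sum of shifted copies of $H^*(P/H,\F_p)$. Its dimension in degree $m$ is eventually a polynomial in $m$ of degree $\rho-1$. The piece $H=1$ has degree $r-1$, and all others have smaller degree, so it cannot be cancelled.
\end{proof}
\end{lemma}

\subsection{End of the proofs}

\begin{prop}\label{prop:vanishing}
Let $E$ be as in Lemma \ref{lem:tangent}, and let $U\to X$ be an \'etale cover in $\Sm(k)$ which is not tame. Suppose that $E$ has descent along $U\times_XB\to B$ for every $k$-morphism $B\to X$ from a smooth curve over $\kb$. Then $E(\Spec\kb)=0$.
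\begin{proof}
There is a point $\Spec K\to X$, with $K$ tamely closed, which does not lift to $U$. The Galois group of $K$ is pro-$p$, so each residue field of $U_K$ contains a cyclic extension of $K$ of degree $p$. Let $L$ be the compositum of these extensions. Its Galois group $P$ is elementary abelian and non-trivial. With $S$ as in Lemma \ref{lem:family}, there is a $K$-morphism $U_K\to(\Spec L)_S$.

Spread this out to a scheme $Z$ of finite type over $X$, a $P$-torsor $Y\to Z$, and a $Z$-morphism $U_Z\to Y_S$. Lemma \ref{lem:curve} gives a totally ramified $P$-curve $C\to Y$. For $B=C/P$ we obtain a factorization
\[
U_B\to C_S\to B.
\]
By hypothesis, $E$ has descent along the base change of $U_B\to B$ to each term of the \v Cech nerve of $C_S\to B$. The map $C_S\to B$ acquires a section over each term of the \v Cech nerve of $U_B\to B$. Computing the limit over the double nerve in both orders, we see that $E$ has descent along $C_S\to B$.

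The \v Cech nerve of this map is $C_{S^{\bullet+1}}$. By Lemma \ref{lem:tangent}, the map
\[
E(\Spec\kb)\to R\mathrm{Hom}_{\F_p}\bigl(C_*(\cE/P,\F_p),E(\Spec\kb)\bigr)
\]
is a retract of an equivalence, hence an equivalence. By Lemma \ref{lem:family}, this forces $E(\Spec\kb)=0$.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
Write $T/p=T\otimes^L_Wk$. For $Z\in\Sm(\kb)$ put
\[
E(Z)=\colim_{Z\to Z_0}(T/p)(Z_0),
\]
where $Z\to Z_0$ runs over the $k$-morphisms to objects of $\Sm(k)$. This is also the filtered colimit over the models of $Z$ over finite extensions of $k$. So $E$ satisfies Nisnevich excision, and $E(\Spec\kb)=\kb$. It is $\A^1$-invariant, either by hypothesis or by Proposition \ref{prop:auto} applied to the functors $H^i(T/p)$.

(1) The complexes $(T/p)(Z_0)$ lie in degrees $\geq-1$, so their totalizations commute with filtered colimits. If $T$ has universal descent along $U\to X$, then $E$ satisfies the descent hypothesis of Proposition \ref{prop:vanishing}. As $E(\Spec\kb)\neq0$, the cover is tame.

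(2) There is a point $\Spec K\to X$, with $K$ tamely closed, whose monodromy group in $G$ is a non-trivial $p$-group. After a finite extension of $K$, this group is a subgroup $P$ of order $p$. Then $Y\to Y/P$ is connected over a $K$-point. Lemma \ref{lem:curve} gives a $P$-equivariant map $C\to Y$ from a totally ramified $P$-curve. Lemma \ref{lem:tangent} for $S=P$ gives a $P$-equivariant retraction $E(C)\to\kb$. The composite
\[
k^{hG}\to(T/p)(Y)^{hG}\to E(C)^{hP}\to\kb^{hP}
\]
therefore induces the restriction map $H^*(G,k)\to H^*(P,\kb)$. By a theorem of Swan \cite{Swa}, this map is non-zero in infinitely many degrees. So $T(Y)^{hG}/p$ is unbounded, and hence so is $T(Y)^{hG}$. The latter is the limit of $T$ on the \v Cech nerve of $Y\to X$.
\end{proof}

Since $\Rt$ is $\A^1$-invariant with bounded values, Theorem \ref{thm:optimal} gives the ``only if'' parts of Theorem \ref{thm:main}(3) and (4). This completes the proof of Theorem \ref{thm:main}.

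We close with a refinement of Voevodsky's observation that \'etale motives with $\Z/p$-coefficients vanish.

\begin{cor}
Let $k$ be algebraically closed, and let $\tau$ be the topology generated by the Nisnevich covers and some class of \'etale covers. Then $\DM(k,\Z/p)$ contains a non-zero object with $\tau$-descent if and only if all covers in the class are tame.
\begin{proof}
If they are tame, take the term $n=1$ in Proposition \ref{prop:DM}. If one of them is not, let $E$ have $\tau$-descent. Proposition \ref{prop:vanishing}, applied to $E(Z\times-)$, gives $E(Z)=0$ for every $Z\in\Sm(k)$.
\end{proof}
\end{cor}

\begin{thebibliography}{MRS2}

\bibitem[AC]{AC} T. Abe and R. Crew, \emph{Integral $p$-adic cohomology theories}, arXiv:2108.07608.

\bibitem[AHI]{AHI} T. Annala, M. Hoyois and R. Iwasa, \emph{Atiyah duality for motivic spectra}, arXiv:2403.01561.

\bibitem[Bha]{Bha} B. Bhatt, \emph{Torsion completions are bounded}, J. Pure Appl. Algebra 223 (2019).

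\bibitem[CP]{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[ESS]{ESS} V. Ertl, A. Shiho and J. Sprang, \emph{Integral $p$-adic cohomology theories for open and singular varieties}, arXiv:2105.11009.

\bibitem[HK]{HK} O. Hyodo and K. Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994).

\bibitem[HM]{HM} L. Hesselholt and I. Madsen, \emph{On the de Rham--Witt complex in mixed characteristic}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem[HS]{HS} K. H\"ubner and A. Schmidt, \emph{The tame site of a scheme}, Invent. Math. 223 (2021).

\bibitem[HT]{HT} K. H\"ubner and M. Temkin, \emph{Largeness of the wild locus}, arXiv:2610.11864.

\bibitem[H\"ub]{Hub} K. H\"ubner, \emph{The adic tame site}, Doc. Math. 26 (2021).

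\bibitem[Ill]{Ill} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem[JS]{JS} \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[KS]{KS} M. Kerz and A. Schmidt, \emph{On different notions of tameness in arithmetic geometry}, Math. Ann. 346 (2010).

\bibitem[KSY]{KSY} B. Kahn, S. Saito and T. Yamazaki, \emph{Reciprocity sheaves}, with appendices by K. R\"ulling, Compos. Math. 152 (2016).

\bibitem[LZ]{LZ} A. Langer and T. Zink, \emph{De Rham--Witt cohomology for a proper and smooth morphism}, J. Inst. Math. Jussieu 3 (2004).

\bibitem[Mer]{Mer} A. Merici, \emph{A motivic integral $p$-adic cohomology}, arXiv:2211.14303.

\bibitem[Mer2]{Mer2} A. Merici, \emph{Motivic $p$-adic tame cohomology}, arXiv:2408.02499.

\bibitem[Mok]{Mok} A. Mokrane, \emph{La suite spectrale des poids en cohomologie de Hyodo--Kato}, Duke Math. J. 72 (1993).

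\bibitem[MRS]{MRS} A. Merici, K. R\"ulling and S. Saito, \emph{A construction of tame sheaves and tame de Rham--Witt cohomology}, arXiv:2605.20858.

\bibitem[MRS2]{MRS2} A. Merici, K. R\"ulling and S. Saito, \emph{Birational and $\A^1$-invariant lattices in the cohomology of the structure sheaf over non-archimedean fields}, arXiv:2605.22046.

\bibitem[MVW]{MVW} C. Mazza, V. Voevodsky and C. Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monogr. 2, 2006.

\bibitem[Nak]{Nak} Y. Nakkajima, \emph{Weight filtration and slope filtration on the rigid cohomology of a variety in characteristic $p>0$}, M\'em. Soc. Math. Fr. 130--131 (2012).

\bibitem[RS]{RS} K. R\"ulling and S. Saito, \emph{Reciprocity sheaves and their ramification filtrations}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[Swa]{Swa} R. G. Swan, \emph{The nontriviality of the restriction map in the cohomology of groups}, Proc. Amer. Math. Soc. 11 (1960).

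\bibitem[Tem]{Tem} M. Temkin, \emph{Relative Riemann--Zariski spaces}, Israel J. Math. 185 (2011).

\end{thebibliography}
\end{document}
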